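\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}

\begin{document}

\title[Real zeros and the number of atoms]{Real zeros of nonnegative ternary forms and the number of atoms in truncated moment problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of atoms needed to solve a truncated moment problem of degree $d$ in $n$ variables. We first construct nonnegative ternary forms of degree $2k$ whose real zero sets are finite and have $\frac32k^2-O(k^{3/2})$ points. This shows that Petrovsky's upper bound is asymptotically sharp, and settles the asymptotic form of a problem of Choi, Lam and Reznick. We then prove that, as $d\to\infty$, the worst-case number of atoms divided by the number of moments tends to $\frac34$ when $n=2$, and to $1$ for every $n\geq3$.
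\end{abstract}

\maketitle

\section{Introduction}

We determine, in every fixed number of variables, the asymptotic number of atoms needed to represent a truncated moment sequence of large degree. In two variables this requires the answer to an older question, about the number of real zeros of a nonnegative polynomial.

Our use of zero sets resembles the method used by Curto, Lee and Yoon \cite{CLY} for the $2$-variable Subnormal Completion Problem. They identify the support of a representing measure with the algebraic variety cut out by the column relations of a moment matrix, and they obtain the densities from a linear system. We go in the opposite direction: we design a variety that is as large as possible, and we force the measure to charge all of its points. Column relations of degree at most $k$ cut out at most $k^2$ isolated points in the plane. To go further we replace the sum of their squares by an arbitrary nonnegative polynomial, as in \cite{dDS} and \cite{BF}. In a corollary on subnormal completions we use a device from \cite{CLY}, translation of the support.

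\begin{problem}\label{atoms}
(Carath\'eodory Number Problem) Let $C(n,d)$ be the least $N$ such that every real sequence $(\gamma_{\mathbf a})_{\mathbf a\in\Z_+^n,\,|\mathbf a|\leq d}$ which has a representing measure on $\R^n$ has one with at most $N$ atoms. For fixed $n$, find the asymptotic behavior of $C(n,d)$ as $d\to\infty$.
\end{problem}

The theorems of Richter \cite{Ric} and Tchakaloff \cite{Tch} give $C(n,d)\leq\binom{n+d}{n}$, the number of moments. In one variable about half as many atoms suffice: $C(1,d)=\lfloor d/2\rfloor+1$ (cf. \cite{CF}, \cite{dDS}). For $n\geq2$, di Dio and Kummer \cite{dDK} used grids to prove that
\[
\liminf_{d\to\infty}\ C(n,d)\Big/\binom{n+d}{n}\geq1-\frac{n}{2^n}.
\]
The right-hand side is close to $1$ for large $n$, but it equals $\frac12$, $\frac58$ and $\frac34$ for $n=2$, $3$ and $4$. The case $n=2$ is tied to the following problem, which goes back to Choi, Lam and Reznick \cite{CLR}.

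\begin{problem}\label{zeros}
(Real Zeros Problem) Let $\mathcal N(k)$ be the largest finite number of zeros in $\RP^2$ of a nonnegative ternary form of degree $2k$. Find the asymptotic behavior of $\mathcal N(k)$ as $k\to\infty$.
\end{problem}

Both problems have an upper bound coming from Petrovsky's work on the ovals of real plane curves.

\begin{theorem}\label{upper}
(i) (\cite{Pet}; cf. \cite{CLR}, \cite{BDIM}) $\mathcal N(k)\leq\frac32k(k-1)+1$.\newline
(ii) (\cite[Corollary 8.4]{RS}) If a positive Borel measure on $\R^2$ has finite moments up to degree $2k-1$, then these moments admit a representing measure with at most $\frac32k(k-1)+1$ atoms.
\end{theorem}

In the other direction, sums of squares give $\mathcal N(k)\geq k^2$. The coefficient of $k^2$ was raised to $\frac{10}9$ in \cite{CLR}, and then to $\frac43$ by Brugall\'e, Degtyarev, Itenberg and Mangolte \cite{BDIM}. To our knowledge, \cite{BDIM} and \cite{dDK} contain the best previous asymptotic lower bounds. We prove that the correct coefficient is $\frac32$, and that
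\[
\lim_{d\to\infty}\ C(n,d)\Big/\binom{n+d}{n}=
\begin{cases}3/4&\text{if }n=2,\\ 1&\text{if }n\geq3.\end{cases}
\]

Our nonnegative polynomials $f$ are defined by $f(u^2,v^2):=\prod P(\pm u,\pm v)$, where $P$ is a real polynomial of degree $k$. Outside the first quadrant $f$ is automatically nonnegative, and its zeros come from zeros of $P$ with one or two imaginary coordinates. B\'ezout's theorem allows about $k^2/2$ of them in each of the three quadrants. The difficulty is to approach this number while keeping $P$ positive on $\R^2$. A natural candidate for $P$ has all the required zeros, but it has the wrong sign in one quadrant. The main point of the paper is that this sign can be repaired by a factor of negligible degree.

Several ingredients are borrowed. Products of the form $\prod P(\pm u,\pm v)$ occur in the theory of dimers and Harnack curves (\cite{KOS}, \cite{KO}). Our candidate is the pull-back of the Harnack curve $1+x+y-xy=0$ under Blaschke products of the kind Newman used to approximate $|x|$ \cite{New}. Pull-backs were already used to multiply zeros in \cite{CLR}. The gluing arguments are elementary versions of Viro's patchworking \cite{Vir}, which is also a main tool in \cite{BDIM}. For $n\geq3$ we start from a well known form of Choi and Lam \cite{CL}.

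In Section \ref{statement} we state our results. In Section \ref{abstractsol} we reduce the $2$-variable case to a question about zeros that survive perturbations, and we answer that question in Sections \ref{builders} and \ref{description}. Section \ref{higher} treats $n\geq3$ and can be read independently of Sections \ref{abstractsol}--\ref{description}.

\section{Notation and Preliminaries}

A positive Borel measure $\mu$ on $\R^n$ is a \textit{representing measure} for $(\gamma_{\mathbf a})_{|\mathbf a|\leq d}$ if $\gamma_{\mathbf a}=\int x^{\mathbf a}\,d\mu$ whenever $|\mathbf a|:=a_1+\cdots+a_n\leq d$. We write $\delta_z$ for the point mass at $z$, and $\mathcal Z(f)$ for the real zero set of $f$. A finite set $Z$ is \textit{independent} for a space $V$ of polynomials (or forms) if for each $z\in Z$ some element of $V$ vanishes on $Z\setminus\{z\}$ but not at $z$. When $V$ consists of all polynomials of degree at most $d$, we say that $Z$ is \textit{independent in degree} $d$.

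\begin{lemma}\label{support}
Let $f\geq0$ on $\R^n$, with $\deg f\leq d$, and assume that $\mathcal Z(f)$ is finite and independent in degree $d$. Then a finite positive measure $\mu$ supported in $\mathcal Z(f)$ is the only representing measure for its moments of degree at most $d$.
\end{lemma}

\begin{proof}
Any representing measure $\nu$ satisfies $\int f\,d\nu=0$, so it is supported in $\mathcal Z(f)$. By independence, the moments determine the mass of each point.
\end{proof}

We recall two standard facts.

\begin{lemma}\label{miranda}
(Poincar\'e--Miranda Theorem; cf. \cite{Kul}) Let $h_1$ and $h_2$ be continuous real functions on a compact rectangle. Assume that $h_1\geq0$ on one side and $h_1\leq0$ on the opposite side, and that $h_2$ has the same property for the other pair of sides. Then $h_1$ and $h_2$ have a common zero.
\end{lemma}

\begin{lemma}\label{ci}
(cf. \cite{EGH}) If two complex ternary forms of degree $k$ are coprime, then the set of their common zeros in $\mathbb{CP}^2$ is finite, and it is independent for the complex forms of degree $2k-2$.
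\end{lemma}

Indeed, such a complete intersection has Hilbert series $(1+t+\cdots+t^{k-1})^2/(1-t)$, so its Hilbert function reaches the final value $k^2$ in degree $2k-2$.

\section{\label{statement}Statement of the Results}

\begin{theorem}\label{thmA}
There is a constant $c$ with the following property. For every $k\geq2$ there is a nonnegative ternary form of degree $2k$ whose zero set in $\RP^2$ is a finite subset of $\R^2$, is independent in degree $2k$, and has at least $\frac32k^2-ck^{3/2}$ points. In particular,
\[
\tfrac32k^2-ck^{3/2}\leq\mathcal N(k)\leq\tfrac32k(k-1)+1 .
\]
\end{theorem}

\begin{theorem}\label{thmB}
(i) $C(2,d)=\frac38d^2+O(d^{3/2})$.\newline
(ii) For each fixed $n\geq3$, $C(n,d)=\binom{n+d}{n}-O(d^{\,n-1/2})$.
\end{theorem}

Real zeros of a nonnegative polynomial are destroyed by small perturbations. We will therefore work with zeros of a more stable kind. Consider the subsets of $\C^2$ given by
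\[
\Pi_1:=\{(is,t)\},\qquad\Pi_2:=\{(s,it)\},\qquad\Pi_3:=\{(is,it)\}\qquad(s,t\in\R\setminus\{0\}),
\]
and let $\Pi$ be their union. The map $q(u,v):=(u^2,v^2)$ sends $\Pi_1$, $\Pi_2$ and $\Pi_3$ onto the three open quadrants of $\R^2$ other than the first.

\begin{definition}
Let $K\subseteq\Pi$ be compact and let $H:K\to\C$ be continuous. We say that $K$ is a \textit{trap} for $H$ if there is an $\varepsilon>0$ such that every continuous $H':K\to\C$ with $|H'-H|\leq\varepsilon$ has a zero. A family of traps is \textit{separated} if their images under $q$ are pairwise disjoint.
\end{definition}

\begin{remark}\label{stable}
A trap for $H$ is also a trap for every continuous function sufficiently close to $H$ on $K$, and for the product of $H$ with any continuous function that has no zeros on $K$. Traps are also preserved by the changes of variables $(u,v)\mapsto(au,bv)$, where $a,b>0$.
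\end{remark}

\section{\label{abstractsol}Abstract Solution in Two Variables}

We now show that traps give rise to independent zeros of a nonnegative form.

\begin{theorem}\label{norm}
Let $k\geq2$, and let $P\in\R[u,v]$ be nonnegative on $\R^2$, of degree at most $k$, with $N$ separated traps. Then there is a nonnegative ternary form $F$ of degree $2k$ whose zero set in $\RP^2$ is a finite subset of $\R^2$, is independent in degree $2k$, and has at least $N$ points.
\end{theorem}

\begin{proof}
If $k$ is odd then $\deg P\leq k-1$, and we can multiply the form obtained for $k-1$ by $x^2+y^2+z^2$. We thus assume that $k$ is even, and we regard $P$ as a nonnegative form of degree $k$ in $(u,v,w)$. Let $\Sigma$ be the group of the four maps $(u,v,w)\mapsto(\pm u,\pm v,w)$. On $\mathbb{CP}^2$, its three nontrivial elements are the sign changes of the three coordinates.

By Remark \ref{stable}, small changes in the coefficients of $P$ preserve the traps. After adding a small multiple of $u^k+v^k+w^k$, we may assume that $P$ is positive definite. After a further perturbation we may also assume that
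\begin{equation}\label{notriple}
\text{no three of the forms }P\circ\sigma\ (\sigma\in\Sigma)\text{ have a common zero in }\mathbb{CP}^2 .
\end{equation}
For, (\ref{notriple}) says that certain resultants do not vanish, and it holds for $(u+v+w)^k$; hence it holds for a dense set of real forms. Observe that (\ref{notriple}) makes the four forms pairwise coprime, since a common component of two of the curves would meet a third.

The product of the four forms is even in $u$ and in $v$, and it has degree $4k$, so it is even in $w$ as well. Thus
\[
F(u^2,v^2,w^2):=\prod_{\sigma\in\Sigma}P(\sigma(u,v,w))
\]
defines a real form $F$ of degree $2k$.

\textbf{Step 1}: \textit{The zeros of $F$.} A point of $\RP^2$ has a representative $(x,y,z)$ with at most one negative coordinate. Let $\zeta$ be a triple of square roots of $x$, $y$ and $z$. If no coordinate is negative, then $\zeta$ is real and $F(x,y,z)>0$. Otherwise, let $\sigma\in\Sigma$ correspond to the sign change of the negative coordinate, and pick $\tau\in\Sigma\setminus\{1,\sigma\}$. Since $\bar\zeta=\pm\sigma\zeta$ and $k$ is even,
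\[
F(x,y,z)=|P(\zeta)|^2\,|P(\tau\zeta)|^2\geq0 .
\]
Suppose that this number is $0$. Replacing $\zeta$ by $\tau\zeta$ if necessary, we have $P(\zeta)=P(\sigma\zeta)=0$. By coprimality, $F$ has only finitely many real zeros. If a coordinate of $\zeta$ were $0$, the corresponding sign change $\rho\notin\{1,\sigma\}$ would fix the point $\zeta$, and $P(\rho\zeta)=0$ would contradict (\ref{notriple}). Therefore all real zeros of $F$ satisfy $xyz\neq0$. Finally, each trap contains a zero of $P(u,v,1)$, and $q$ maps these zeros to $N$ distinct zeros of $f(x,y):=F(x,y,1)$.

\textbf{Step 2}: \textit{Independence.} We now set $w=1$. By Step 1 and (\ref{notriple}), for each $a\in\mathcal Z(f)$ we can choose $\zeta_a\in(\C\setminus\{0\})^2$ and $\sigma_a\in\Sigma\setminus\{1\}$ such that $q(\zeta_a)=a$ and
\[
P(\rho\zeta_a)=0\iff\rho\in\{1,\sigma_a\}\qquad(\rho\in\Sigma).
\]
Fix $a$, write $\sigma:=\sigma_a$, and pick $\tau\notin\{1,\sigma\}$. The set $S:=\{P=P\circ\sigma=0\}\subseteq\C^2$ is invariant under $\sigma$. Lemma \ref{ci} provides $h\in\C[u,v]$, of degree at most $2k-2$, with $h(\zeta_a)=1$ and $h=0$ on the rest of $S$. Let
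\[
H:=h\cdot(P\circ\tau)\cdot(P\circ\tau\sigma),\qquad g(u^2,v^2):=\sum_{\rho\in\Sigma}H(\rho(u,v)).
\]
Then $g$ is a polynomial of degree at most $2k-1$.

Suppose that $H(\rho\zeta_b)\neq0$ for some $b\in\mathcal Z(f)$ and $\rho\in\Sigma$. Then the coset $\tau\rho\{1,\sigma\}$ is disjoint from $\{1,\sigma_b\}$. In $\Sigma$, cosets of two different subgroups of order $2$ always meet. Hence $\sigma_b=\sigma$ and $\rho\in\{1,\sigma\}$, so that $\rho\zeta_b\in S$. The choice of $h$ now gives $\rho\zeta_b=\zeta_a$, that is, $b=a$ and $\rho=1$. On the other hand, $H(\zeta_a)\neq0$. It follows that the real part of $g/g(a)$ equals $1$ at $a$ and vanishes on the rest of $\mathcal Z(f)$.
\end{proof}

\section{\label{builders}Blaschke Products as Trap Builders}

Let $L\geq2$ be an even integer. For an integer $\nu\geq4$ we define
\[
p_\nu(u):=\prod_{j=1}^{\nu L}\bigl(1+e^{-j/\nu}u\bigr),\qquad B_\nu(u):=\frac{p_\nu(-u)}{p_\nu(u)} .
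\]
Thus $B_\nu$ is a Blaschke product for the right half-plane, and $|B_\nu|=1$ on the imaginary axis.

\begin{lemma}\label{estimates}
(i) $|B_\nu(u)|\leq\frac1{16}$ for $1\leq u\leq e^L$, and $0\leq B_\nu(u)\leq1$ for all other $u\geq0$.\newline
(ii) For $1\leq j\leq\nu L$ there is a compact interval $J_j\subseteq(e^{(j-1/2)/\nu},e^{(j+1/2)/\nu})$ at whose endpoints $B_\nu$ has opposite signs and modulus at least $e^{-5\nu}$.\newline
(iii) $|p_\nu(is)|\geq e^{-3\nu}p_\nu(|s|)$ for all $s\in\R$.
\end{lemma}

\begin{proof}
We have $B_\nu(e^x)=\prod_j\tanh\frac12(j/\nu-x)$.

(i) If $0\leq x\leq L$, at least $\nu$ indices satisfy $|j/\nu-x|\leq1$, and $\tanh\frac12<\frac12$. For other $x$ all factors have the same sign, and their number is even.

(ii) The function $\psi(x):=-\log\tanh\frac x2$ is positive and convex on $(0,\infty)$, with integral $\pi^2/4$. For $x=(j\pm\frac12)/\nu$ we therefore have
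\[
-\log|B_\nu(e^x)|\leq2\sum_{l\geq0}\psi\Bigl(\frac{l+1/2}{\nu}\Bigr)\leq2\nu\int_0^\infty\psi<5\nu .
\]
Between these two points $B_\nu$ has exactly one zero, which is simple. It remains to move both points slightly inward.

(iii) For $y>0$ we have $|1+iy|/(1+y)\geq\max(1,y)/(1+y)\geq\exp(-\min(y,1/y))$. When $y$ runs over the numbers $e^{-j/\nu}|s|$, the sum of these minima is at most $2/(1-e^{-1/\nu})\leq2(\nu+1)\leq3\nu$.
\end{proof}

Note that (i) already holds for $\nu=4$. We will use a large value of $\nu$ to produce zeros, and the value $\nu=4$ to repair signs.

\begin{theorem}\label{box}
There is a constant $c_1$ such that, for every $m\geq1$, some polynomial $P\in\R[u,v]$ of degree at most $m$ in each variable is nonnegative on $\R^2$ and has at least $3m^2-c_1m^{3/2}$ separated traps.
\end{theorem}

\begin{proof}
By enlarging $c_1$, we may assume that $m$ is large. Let
\[
L:=2\lfloor\sqrt m/2\rfloor,\qquad\lambda:=\lfloor m/L\rfloor-4,\qquad M:=\lambda L,\qquad A:=21 .
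\]
Then $\lambda\geq4$, $L>2A$, $\lambda=O(\sqrt m)$ and $M=m-O(\sqrt m)$. Write $p:=p_\lambda$ and $B:=B_\lambda$, and define
\begin{align*}
T&:=p(u)p(v)+p(-u)p(v)+p(u)p(-v)-p(-u)p(-v),\\
G&:=6p_4(u)p_4(v)+2p_4(-u)p_4(v)+2p_4(u)p_4(-v)-p_4(-u)p_4(-v).
\end{align*}
The polynomial $W:=p\,p_4$ has positive coefficients and even degree $D:=(\lambda+4)L\leq m$. We let
\[
E(u):=W(u)+W(-u),\qquad r(u):=W(1)+W(e^L)(e^{-L}u)^D,
\]
and finally
\begin{equation}\label{defP}
P:=GT+R,\qquad\text{where }R:=88\bigl(r(u)E(v)+E(u)r(v)\bigr).
\end{equation}
The polynomial $P$ is symmetric in $u$ and $v$, and it has degree at most $m$ in each variable.

\textbf{Step 1}: \textit{$P\geq0$ on $\R^2$.} For real $u$, Lemma \ref{estimates}(i) gives
\[
E(u)=W(|u|)\bigl(1+B(|u|)B_4(|u|)\bigr)\geq\tfrac12W(|u|).
\]
In particular, $R\geq0$ on $\R^2$.

Suppose that $1\leq|u|,|v|\leq e^L$. In each of $T$ and $G$, exactly one of the four products has two positive arguments. By Lemma \ref{estimates}(i), the other three products are smaller in modulus by a factor of at least $16$. The moduli of their coefficients add up to at most $10$, so the first product determines the sign. Hence $T$ and $G$ are both negative if $u,v<0$, and both positive otherwise. Thus $P>0$.

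Suppose next that $|u|\leq1$ or $|u|\geq e^L$. Since $W$ has positive coefficients, $W(|u|)\leq r(u)$. Therefore
\[
|GT|\leq44\,W(|u|)W(|v|)\leq88\,r(u)E(v)\leq R,
\]
and $P\geq0$. The remaining case follows by symmetry.

\textbf{Step 2}: \textit{The term $R$ is negligible on}
\[
\Omega:=\{(u,v)\in\Pi:\ e^A\leq|u|,|v|\leq e^{L-A}\}.
\]
We first bound $G$ from below. Let $(u,v)\in\Omega\cap\Pi_1$, $\xi:=B_4(u)$ and $b:=B_4(|v|)$, so that $|\xi|=1$ and $|b|\leq\frac1{16}$. Then
\[
\frac{G(u,v)}{p_4(u)p_4(|v|)}=
\begin{cases}(6+2\xi)+b(2-\xi)&\text{if }v>0,\\ b(6+2\xi)+(2-\xi)&\text{if }v<0,\end{cases}
\]
and both expressions have modulus at least $\frac12$. The case of $\Pi_2$ is symmetric. On $\Pi_3$ we have $|G|\geq(6-2-2-1)|p_4(u)p_4(v)|$. By Lemma \ref{estimates}(iii), it follows that $|G|\geq\frac12e^{-24}p_4(|u|)p_4(|v|)$ on $\Omega$. We now introduce the positive continuous function
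\[
\Lambda(u,v):=2\max\{|p(u)|,|p(-u)|\}\cdot\max\{|p(v)|,|p(-v)|\}.
\]
Another application of Lemma \ref{estimates}(iii) yields
\begin{equation}\label{lower}
|G\Lambda|\geq e^{-24-6\lambda}\,W(|u|)W(|v|)\quad\text{on }\Omega .
\end{equation}

To bound $R$, write $W(u)=\prod_\theta(1+e^{-\theta}u)$, where $\theta$ runs over a list of $D$ numbers in $(0,L]$. For $e^A\leq s\leq e^{L-A}$ we have
\[
\frac{r(s)}{W(s)}=\prod_\theta\frac{1+e^{-\theta}}{1+e^{-\theta}s}+\prod_\theta\frac{1+e^{\theta-L}}{1+e^\theta/s}.
\]
All factors are at most $1$. In the first product, the factors with $\theta\leq1$ are at most $2e^{1-A}\leq e^{2-A}$, and there are at least $\lambda$ of them. The same is true in the second product for the factors with $\theta>L-1$. Hence $r(s)\leq2e^{(2-A)\lambda}W(s)$. Since $|r(u)|\leq r(|u|)$ and $|E(u)|\leq2W(|u|)$ for all complex $u$, we get
\[
|R|\leq704\,e^{(2-A)\lambda}\,W(|u|)W(|v|)\quad\text{on }\Omega .
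\]
We combine this with (\ref{lower}). As $A=21$, $\lambda\geq4$ and $2816<e^8$, the result is
\begin{equation}\label{error}
\Bigl|\frac{P}{G\Lambda}-\frac T\Lambda\Bigr|\leq704\,e^{24-13\lambda}\leq\tfrac14e^{-5\lambda}\quad\text{on }\Omega .
\end{equation}

\textbf{Step 3}: \textit{Traps in $\Pi_1$ and $\Pi_2$.} For real $s$ we have $p(is)=|p(is)|e^{i\alpha(s)}$, where
\[
\alpha(s):=\sum_{j=1}^{M}\arctan(e^{-j/\lambda}s)
\]
is odd and strictly increasing. From $\arctan y\leq\min(\frac\pi2,y)$ and $\frac\pi2-\arctan y=\arctan\frac1y$ $(y>0)$ we see that $\alpha(e^A)$ and $\frac\pi2M-\alpha(e^{L-A})$ are both $O(\lambda)$. Thus $\alpha$ maps $[e^A,e^{L-A}]$ onto an interval $I\subseteq(0,\infty)$ of length $\frac\pi2M-O(\lambda)$.

Since $T=(p(u)+p(-u))\,p(v)+(p(u)-p(-u))\,p(-v)$, we have
\begin{equation}\label{Tone}
\frac T\Lambda(is,v)=
\begin{cases}\cos\alpha(s)+iB(v)\sin\alpha(s)&\text{if }v>0,\\ B(-v)\cos\alpha(s)+i\sin\alpha(s)&\text{if }v<0.\end{cases}
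\end{equation}
For $l\in\Z$ let $I_l:=[\frac{l\pi}2-\frac\pi6,\frac{l\pi}2+\frac\pi6]$; these intervals are pairwise disjoint. Let $J_j$ be the intervals in Lemma \ref{estimates}(ii) for $\nu=\lambda$. Whenever $I_l\subseteq I$ and $\lambda A<j<\lambda(L-A)$, consider the rectangle
\[
K_{l,j}:=\{(is,v):\ \alpha(s)\in I_l,\ (-1)^{l+1}v\in J_j\}\subseteq\Omega .
\]
Suppose that $l$ is odd, so that $v>0$. On the two sides where $s$ is constant, the real part of (\ref{Tone}) equals $\frac12$ and $-\frac12$, in some order. On $I_l$ the sine has constant sign and modulus at least $\frac12$. Hence, on the other two sides, the imaginary part has opposite signs and modulus at least $\frac12e^{-5\lambda}$. For even $l$ the same holds with the real and imaginary parts interchanged.

By Lemma \ref{miranda}, every continuous function within $\frac12e^{-5\lambda}$ of $T/\Lambda$ on $K_{l,j}$ has a zero. By (\ref{error}), $K_{l,j}$ is a trap for $P/(G\Lambda)$, and hence for $P$. There are $M-O(\lambda)$ admissible values of $l$, and $M-O(\lambda)$ admissible values of $j$. These traps are separated, because $s>0$ on each of them and $q(is,v)$ determines $s$ and $|v|$. By symmetry, $\Pi_2$ contains the same number of separated traps.

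\textbf{Step 4}: \textit{Traps in $\Pi_3$.} In the coordinates $\alpha:=\alpha(s)$ and $\beta:=\alpha(t)$ we have
\[
\frac T\Lambda(is,it)=\cos(\alpha-\beta)+i\sin(\alpha+\beta).
\]
For $l$ odd and $l'$ even, consider the square given by $\alpha-\beta\in I_l$ and $\alpha+\beta\in I_{l'}$. On one pair of opposite sides the real part takes the values $\pm\frac12$, and on the other pair the imaginary part does. As in Step 3, each such square contained in $\{\alpha\in I,\ |\beta|\in I\}$ gives a trap for $P$. The centers of the squares form a translate of a lattice of covolume $\pi^2/2$, so the number of these traps is
\[
\frac{2|I|^2}{\pi^2/2}-O(M)=M^2-O(\lambda M).
\]
On the set where $\alpha>0$, the map $q$ identifies $(\alpha,\beta)$ only with $(\alpha,-\beta)$. This reflection interchanges $\alpha-\beta$ and $\alpha+\beta$. Since $l$ and $l'$ have different parities, it moves each of our squares off all of them. The traps are therefore separated.

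The three families have images in different quadrants. Together they contain $3M^2-O(\lambda M)=3m^2-O(m^{3/2})$ traps, as desired.
\end{proof}

\section{\label{description}Description of the Extremal Measures in Two Variables}

Theorem \ref{box} controls the degree in each variable, whereas Theorem \ref{norm} involves the total degree. To pass from one to the other, we cut the triangle of exponents into a square and two smaller triangles.

\begin{lemma}\label{glue}
Let $m\geq2$ be even, and let $P_0$ and $P_1$ be nonnegative on $\R^2$, with $N_0$ and $N_1$ separated traps, respectively. Assume that $P_0$ has degree at most $m$ in each variable, and that $\deg P_1\leq m-2$. Then, for small $t>0$,
\[
Q_t(u,v):=P_0(u,v)+t\,u^{m+2}P_1(tu,v)+t\,v^{m+2}P_1(u,tv)
\]
is nonnegative on $\R^2$, has degree at most $2m$, and has $N_0+2N_1$ separated traps.
\end{lemma}

\begin{proof}
The first two assertions are clear. As $t\to0$ we have, uniformly on compact sets,
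\begin{gather*}
Q_t(u,v)\to P_0(u,v),\\
t^{m+1}Q_t(u/t,v)\to u^{m+2}P_1(u,v),\qquad t^{m+1}Q_t(u,v/t)\to v^{m+2}P_1(u,v).
\end{gather*}
By Remark \ref{stable}, for small $t$ the traps of $P_0$ are traps for $Q_t$. So are the images of the traps of $P_1$ under $(u,v)\mapsto(u/t,v)$ and under $(u,v)\mapsto(u,v/t)$. Since traps are compact and avoid the axes, the union of these three families is separated for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We claim that, for a suitable $c$ and all $k\geq0$, some polynomial of degree at most $k$ is nonnegative on $\R^2$ and has at least $\frac32k^2-ck^{3/2}$ separated traps. For $k\leq3$ and $c\geq3$ the constant $1$ will do. For $k\geq4$ we argue by induction, with $m:=2\lfloor k/4\rfloor$. By Theorem \ref{box} and Lemma \ref{glue}, there is a nonnegative polynomial of degree at most $2m\leq k$ whose number of separated traps is at least
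\[
3m^2-c_1m^{3/2}+3(m-2)^2-2c(m-2)^{3/2}\ \geq\ \tfrac32k^2-\Bigl(c_2+\frac c{\sqrt2}\Bigr)k^{3/2}.
\]
Here $c_2$ depends only on $c_1$, and we have used $(k-3)/2\leq m\leq k/2$. The claim follows once $c\geq c_2+c/\sqrt2$. Theorem \ref{norm} now provides the required form, and the upper bound is Theorem \ref{upper}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(i)]
Let $k:=\lfloor d/2\rfloor$, let $Z\subseteq\R^2$ be the zero set in Theorem \ref{thmA}, and let
\begin{equation}\label{mu}
\mu:=\frac1{|Z|}\sum_{z\in Z}\delta_z .
\end{equation}
By Lemma \ref{support}, the moments of $\mu$ of degree at most $d$ have no other representing measure. Hence $C(2,d)\geq\frac32k^2-ck^{3/2}$.

Conversely, a sequence of degree $d$ with a representing measure has a finitely atomic one. Applying Theorem \ref{upper}(ii) to that measure, in degree $2k+1\geq d$, we obtain $C(2,d)\leq\frac32k(k+1)+1$.
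\end{proof}

We briefly return to the setting of \cite{CLY}. A commuting $2$-variable weighted shift is subnormal if and only if its moments are those of a compactly supported probability measure on $\R_+^2$, its \textit{Berger measure} \cite{JL}. The initial weights $\Omega_m=\{(\alpha_{\mathbf k},\beta_{\mathbf k})\}_{|\mathbf k|\leq m}$ determine, and are determined by, the moments of degree at most $m+1$.

\begin{corollary}
There are families of positive weights $\Omega_m$ which admit exactly one subnormal completion, and for which the Berger measure of this completion has $\frac38m^2+O(m^{3/2})$ atoms.
\end{corollary}

\begin{proof}
Take $d=m+1$ in (\ref{mu}) and, as in \cite[Section 7]{CLY}, translate the support into the open positive quadrant. The translated measure is the Berger measure of a subnormal shift with positive weights. Translations preserve the polynomials of degree at most $d$, so the measure is still determined by its moments of degree at most $d$.
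\end{proof}

\section{\label{higher}Tchakaloff's Bound Is Asymptotically Sharp for $n\geq3$}

We begin with a real form which is \textit{multiquadratic}, that is, homogeneous of degree $2$ in each of $n$ pairs of variables. Its zeros are regarded as points of $(\RP^1)^n$.

\begin{lemma}\label{seed}
For every $n\geq3$ there is a nonnegative multiquadratic form $h_n$ with exactly $2^n$ zeros in $(\RP^1)^n$, and these zeros are independent for the multilinear forms.
\end{lemma}

\begin{proof}
For $n=3$ we homogenize the Choi--Lam polynomial $1+x^2y^2+y^2z^2+z^2x^2-4xyz$ in each variable separately, with $x=x_1/x_0$, and so on:
\[
h_3:=(x_0y_0z_0)^2+(x_1y_1z_0)^2+(x_0y_1z_1)^2+(x_1y_0z_1)^2-4x_0x_1y_0y_1z_0z_1 .
\]
By the arithmetic-geometric mean inequality, $h_3\geq0$. Equality holds precisely when the four squares are equal and $x_0x_1y_0y_1z_0z_1\geq0$. If the squares are nonzero, we obtain the four points of $\{\pm1\}^3$ with $xyz=1$. If they are zero, we obtain
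\[
(\infty,0,0),\quad(0,\infty,0),\quad(0,0,\infty),\quad(\infty,\infty,\infty).
\]
A trilinear form vanishing at the last four points is, in affine coordinates, a linear combination of $1$, $xy$, $yz$ and $zx$. On the first four points these monomials are the four characters of a group of order $4$. Thus no nonzero trilinear form vanishes at all eight points. As the trilinear forms have dimension $8$, the points are independent.

Given $h_n$, let $h_n'$ be obtained from it by a rotation in the first pair of variables, chosen so that $h_n$ and $h_n'$ have no common zero. Let $h_{n+1}:=w_0^2h_n+w_1^2h_n'$. Its zeros are those of $h_n$ with $w_1=0$, together with those of $h_n'$ with $w_0=0$. Multiplying the interpolating forms for these two sets by $w_0$ and $w_1$, respectively, we see that the union is independent.
\end{proof}

For even $m\geq2$, let $V_m$ be the space of real polynomials of degree at most $m$ in each of $x_1,\dots,x_n$.

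\begin{lemma}\label{peak}
Let $n\geq3$. There is a set $Z\subseteq(\R\setminus\{0\})^n$ of $m^n$ points with the following property. For each $z\in Z$ and each open neighborhood $U$ of $z$, some $g\in V_m$ satisfies $g\leq0$ on $\R^n\setminus U$ and $\sum_{y\in Z}g(y)>0$.
\end{lemma}

\begin{proof}
Write $m=2k$, $X:=(\R\cup\{\infty\})^n$ and $\Theta(x):=\prod_l(1+x_l^2)^k$. For each $g\in V_m$, the quotient $g/\Theta$ extends continuously to the compact space $X$. For $\theta\in\R$, let $\varphi(s)$ be the pair formed by the real and imaginary parts of $e^{i\theta}(1+is)^k$. It induces a $k$-to-one covering $\R\cup\{\infty\}\to\RP^1$. Let
\[
F(x):=h_n(\varphi(x_1),\dots,\varphi(x_n))\in V_m .
\]
Then $F/\Theta\geq0$ on $X$. Its zero set $Z$ consists of $2^n$ disjoint grids of size $k\times\cdots\times k$, one over each zero of $h_n$. We choose $\theta$ so that no point of $Z$ has a coordinate equal to $0$ or $\infty$.

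Let $z\in Z$. By Lemma \ref{seed}, some multilinear form in $\varphi(x_1),\dots,\varphi(x_n)$ is nonzero at $z$ and vanishes on the grids not containing $z$. We multiply it by a Lagrange polynomial for the remaining grid, of degree $k-1$ in each variable. After scaling, we obtain $\ell\in V_m$ with $\ell(z)=1$ and $\ell=0$ on $Z\setminus\{z\}$.

Choose $\varepsilon>0$ with $\varepsilon\sum_{y\in Z}\Theta(y)<1$. The set of points of $X\setminus U$ where $\ell/\Theta\geq\varepsilon$ is compact and disjoint from $Z$, so $F/\Theta$ has a positive lower bound on it. Hence $g:=\ell-\varepsilon\Theta-\kappa F$ has the required properties when the constant $\kappa$ is large.
\end{proof}

We now place copies of $Z$ at many different scales. Localizing the resulting measure by a suitable even monomial will isolate any one of the copies.

\begin{theorem}\label{many}
Let $n\geq3$, let $m\geq2$ be even, and let $d\geq nm$. Then
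\[
C(n,d)\geq\Bigl(\frac m{m+2}\Bigr)^n\frac{(d-nm)^n}{n!}.
\]
\end{theorem}

\begin{proof}
Let $b:=m+2$ and $\mathcal J:=\{\mathbf j\in\Z_+^n:\ b|\mathbf j|+nm\leq d\}$. Then
\begin{equation}\label{count}
|\mathcal J|=\binom{\lfloor(d-nm)/b\rfloor+n}{n}\geq\frac{(d-nm)^n}{b^n\,n!}.
\end{equation}
Let $Z$ be as in Lemma \ref{peak}. Choose pairwise disjoint bounded open neighborhoods $U_z$ $(z\in Z)$ whose closures avoid the coordinate hyperplanes, and let $g_z\in V_m$ be the corresponding polynomials. For $t>0$ write $t^{\mathbf j}x:=(t^{j_1}x_1,\dots,t^{j_n}x_n)$. With $\omega(\mathbf j):=\frac12\sum_l(bj_l^2+mj_l)$, define
\[
\mu_t:=\sum_{\mathbf j\in\mathcal J}\ \sum_{y\in Z}t^{\omega(\mathbf j)}\,y^{-b\mathbf j}\,\delta_{t^{-\mathbf j}y}.
\]
This is a positive measure, because $b$ is even. For $\mathbf i\in\mathcal J$ and $z\in Z$, let
\[
H_{\mathbf i,z}(x):=t^{-\omega(\mathbf i)}\,(t^{\mathbf i}x)^{b\mathbf i}\,g_z(t^{\mathbf i}x).
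\]
This polynomial has degree at most $d$, and it is nonpositive outside $t^{-\mathbf i}U_z$.

Consider a monomial $x^{\mathbf a}$ of $g_z$, so that $0\leq a_l\leq m$ for all $l$. Its contribution to the integral of $H_{\mathbf i,z}$ against the $\mathbf j$-th part of $\mu_t$ is its coefficient times $t^{\eta}\sum_{y\in Z}y^{b\mathbf i-b\mathbf j+\mathbf a}$, where
\begin{align*}
\eta&=\omega(\mathbf j)-\omega(\mathbf i)+(\mathbf i-\mathbf j)\cdot(b\mathbf i+\mathbf a)\\
&=\sum_l\Bigl[\frac b2(j_l-i_l)^2+(j_l-i_l)\Bigl(\frac m2-a_l\Bigr)\Bigr]\ \geq\ \sum_l|j_l-i_l| .
\end{align*}
Thus $\eta=0$ if $\mathbf j=\mathbf i$, and $\eta\geq1$ otherwise. It follows that
\[
\lim_{t\to0}\int H_{\mathbf i,z}\,d\mu_t=\sum_{y\in Z}g_z(y)>0 .
\]
Fix $t$ so small that all these integrals are positive and the sets $t^{-\mathbf i}U_z$ are pairwise disjoint. A positive measure with the same moments as $\mu_t$ up to degree $d$ must then charge each of these sets. If it is finitely atomic, it has at least $m^n|\mathcal J|$ atoms, and (\ref{count}) completes the proof.
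\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(ii)]
For large $d$, take $m:=2\lfloor\sqrt d\rfloor$ in Theorem \ref{many}. This gives $C(n,d)\geq d^n/n!-O(d^{\,n-1/2})$. On the other hand, $C(n,d)\leq\binom{n+d}n=d^n/n!+O(d^{\,n-1})$.
\end{proof}

\begin{remark}
The measures used for the lower bounds have finite support, so an invertible affine map carries them into any given ball. The lower bounds in Theorem \ref{thmB} therefore hold for the truncated $K$-moment problem whenever $K\subseteq\R^n$ has nonempty interior.
\end{remark}

\begin{remark}
Our results are asymptotic. They do not determine $\mathcal N(k)$ or $C(n,d)$ in any given degree, and the constants in Section \ref{builders} are too large to improve the known examples of small degree. We do not know whether the error term $O(k^{3/2})$ in Theorem \ref{thmA} can be replaced by $O(k)$.
\end{remark}

\end{document}
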